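\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\bd{\partial}
\def\D{\Delta}
\def\cD{\overline{\Delta}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{Holomorphic functions vanishing on Cartesian products:\\ The Elekes--Szab\'o theorem beyond polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $F$ be a holomorphic function of three variables whose zero set is irreducible and is not an axis-parallel cylinder, and let $A,B,C$ be sets of $n$ complex numbers. We prove that inside any fixed compact set $F$ has $O(n^{12/7})$ zeros on $A\times B\times C$, unless the equation $F=0$ is locally a group law. For polynomials no compact set is needed. This extends the theorem of Raz, Sharir, and De Zeeuw from polynomials to holomorphic functions, and lowers its exponent from $11/6$ to the value that Solymosi and Zahl reached for polynomials and real sets. Over $\R$ we obtain the same dichotomy for every surface definable in an o-minimal structure.

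The main tool is a Szemer\'edi--Trotter bound, with no loss in the exponent, for analytic families of complex curves.
\end{abstract}

\section{Introduction}\label{sec:intro}

Elekes and R\'onyai \cite{ER00} discovered that the graph of a real bivariate polynomial meets an $n\times n\times n$ grid in $o(n^2)$ points, unless the polynomial is a sum or a product in disguise. Elekes and Szab\'o \cite{ES12} found the corresponding dichotomy for algebraic surfaces in $\C^3$. Raz, Sharir, and De Zeeuw \cite{RSZ}, building on \cite{SSS,RSS}, made it quantitative. They showed that an irreducible polynomial $F$ of degree $d$ that involves all three variables either has a group-related form, or satisfies
\[
|Z(F)\cap(A\times B\times C)|=O(d^{13/2}n^{11/6})
\]
for all $A,B,C\subset\C$ of size $n$. Here $Z(F)$ is the zero set of $F$. For fixed $d$ and sets of \emph{real} numbers, Solymosi and Zahl \cite{SZ} lowered the exponent to $12/7$. An example of Makhul, Roche-Newton, Warren, and De Zeeuw \cite{MRWZ} shows that it cannot go below $3/2$. Chernikov, Peterzil, and Starchenko \cite{CPS} proved versions of the dichotomy in model-theoretic settings, including the o-minimal one, with smaller savings in the exponent than \cite{SZ}.

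\paragraph{Our results.}
The exceptional form in \cite{RSZ} is a local analytic condition, and it makes sense for any holomorphic $F$. We show that the theorem holds in that generality, with exponent $12/7$. The surface may be singular, and it may contain axis-parallel lines.

\begin{theorem}[{\bf Balanced case}]\label{thm:main1}
Let $F$ be holomorphic on an open set $\Omega\subset\C^3$. Assume that $Z(F)$ is an irreducible analytic set on which none of $F_x,F_y,F_z$ vanishes identically. Then one of the following holds.\\
$(i)$ For every compact $K\subset\Omega$ and all $A,B,C\subset\C$ of size $n$,
\[
|Z(F)\cap K\cap(A\times B\times C)|=O(n^{12/7}),
\]
with a constant that depends only on $F$ and $K$.\\
$(ii)$ Outside an analytic subset of dimension at most one, each point of $Z(F)$ has a neighborhood $D_1\times D_2\times D_3$ in which $Z(F)$ is given by an equation
\[
\varphi_1(x)+\varphi_2(y)+\varphi_3(z)=0,
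\]
with injective holomorphic functions $\varphi_i:D_i\to\C$.
\end{theorem}

The alternatives exclude each other, because under $(ii)$ the preimages of short arithmetic progressions give $\Omega(n^2)$ zeros. The compact set cannot be omitted: the entire function $x+y+y^2\sin\pi x-z$ does not satisfy $(ii)$, but it has $\binom n2$ zeros in $\{1,\dots,n\}^3$. For polynomials it can be omitted. This is part of the next statement, which contains Theorem~\ref{thm:main1}.

\begin{theorem}[{\bf Unbalanced case}]\label{thm:main2}
Theorem~\ref{thm:main1} remains true with the following in place of $(i)$.\\
$(i^*)$ For every compact $K\subset\Omega$ and all finite $A,B,C\subset\C$,
\[
|Z(F)\cap K\cap(A\times B\times C)|=O\Big((|A||B||C|)^{4/7}+(|A|+|B|)|C|^{1/2}+|C|\Big).
\]
If $F$ is a polynomial of degree $d$ and $\Omega=\C^3$, then $K$ may be replaced by $\C^3$, and the constant depends only on $d$.
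\end{theorem}

Over $\R$, analyticity and compactness can both be replaced by definability.

\begin{theorem}[{\bf Real case}]\label{thm:main3}
Let $S\subset\R^3$ be a set of dimension at most two that is definable in an o-minimal expansion of the real field. Then one of the following holds.\\
$(i^*)_\R$ For all finite $A,B,C\subset\R$, the size of $S\cap(A\times B\times C)$ obeys the bound in $(i^*)$.\\
$(ii)_\R$ In some open box that meets $S$, the set $S$ is given by $\varphi_1(x)+\varphi_2(y)+\varphi_3(z)=0$, where each $\varphi_i$ is continuous and either strictly monotone or zero, and not all are zero.\\
The constant in $(i^*)_\R$ is uniform as $S$ ranges over a definable family.
\end{theorem}

For example, the zero sets of real polynomials with at most $k$ terms belong to a single family definable in the real exponential field, which is o-minimal \cite{Wil}. So for real polynomials and real sets, the constant in Theorem~\ref{thm:main2} can be bounded in terms of the number of terms, whatever the degree.

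\paragraph{Discussion.}
We keep the outline of \cite{SSS,RSZ}, in which two zeros with the same third coordinate become an incidence between a point and a curve. From \cite{SZ} we take the idea of using only pairs of zeros that are close to each other. Two ingredients are then missing. Closeness in \cite{SZ} refers to the order of $\R$. Also, the incidence bounds over $\C$ that we know of \cite{Toth,Zahl,SdZ,SSZ,Lewko,MX} concern lines or algebraic curves, whereas our curves may be transcendental, and they may end at places that vary from one curve to another.

One device supplies both ingredients. We say that a complex number lies between two others if it sees them at an angle of at least $\pi/3$. The role of a sign change of a real function is then played by a definite change in the argument of a holomorphic function. We show that many pairs can be selected from any finite subset of $\C$, in such a way that each function of a given analytic family undergoes such a change on only $O(1)$ pairs. These pairs behave like consecutive real numbers, and a direct count gives the Szemer\'edi--Trotter bound.

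Planar proximity graphs were used as a substitute for order by Solymosi and Tardos \cite{ST} and by Konyagin and Rudnev \cite{KR}. The division into cones in Lemma~\ref{lem:between} is that of Yao \cite{Yao}, and working with annuli alongside discs follows the complex cells of Binyamini and Novikov \cite{BN}.

We do not narrow the gap between $3/2$ and $12/7$ for real polynomials. Our constants are also not explicit, so we do not recover the polynomial dependence on $d$ in \cite{RSZ}.

\paragraph{Applications.}
Let $f(x,y)$ be holomorphic on a connected open set, with $f_xf_y\not\equiv0$ and $\bd_x\bd_y\log(f_x/f_y)\not\equiv0$. Applying $(i^*)$ to $F=z-f(x,y)$ and $C=f(A\times B)$ gives $|f(A\times B)|=\Omega(n^{3/2})$, whenever $|A|=|B|=n$ and $A\times B$ lies in a fixed compact subset of the domain. We also extend the results of \cite{ES13,RSZ} on collinear triples to transcendental curves.

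\begin{theorem}\label{thm:triples}
Let $\gamma$ be an irreducible analytic curve in an open subset of $\C^2$, not contained in an algebraic curve of degree at most three, and let $K\subset\gamma$ be compact. Then any $n$ points of $K$ span $O(n^{12/7})$ collinear triples of distinct points.
\end{theorem}

\paragraph{Organization.}
Section~\ref{sec:main} proves Theorem~\ref{thm:main2}, assuming two propositions and an incidence bound. The propositions are proved in Section~\ref{sec:key} and the incidence bound in Section~\ref{sec:inc}. Sections~\ref{sec:real} and~\ref{sec:triples} prove Theorems~\ref{thm:main3} and~\ref{thm:triples}. The appendix states the facts (T1)--(T4) from o-minimal geometry that we use throughout.

\section{Proof of Theorem \ref{thm:main2}}\label{sec:main}

We write $D(o,r)$ for an open disc, $\D_r=D(0,r)$, and $\|\cdot\|$ for the maximum norm.

\subsection{Curvature}
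Near a point of $Z(F)$ at which $F_xF_yF_z\ne0$, the surface is a graph $y=y(x,z)$ with $y_xy_z\neq0$. Put
\[
g:=-y_z/y_x=-F_z/F_x,\qquad h:=\bd_z\log g,\qquad \kappa:=\bd_x h,
\]
where $\bd_x,\bd_z$ refer to the local coordinates $(x,z)$. Thus $g$ equals $dx/dz$ along the curves on which $y$ is constant. Up to normalization, $\kappa$ is the Blaschke curvature of the surface. The following test is classical; compare \cite[Lemma 33]{ES12}.

\begin{lemma}\label{lem:flat}
Near such a point, $Z(F)$ has the form in $(ii)$ if and only if $\kappa$ vanishes identically.
\end{lemma}
\begin{proof}
The form in $(ii)$ gives $g=-\varphi_3'(z)/\varphi_1'(x)$, and hence $\kappa=0$. Conversely, if $\kappa=0$ on a small bidisc, then $g$ can be written in this way with $\varphi_1'\varphi_3'\ne0$. The function $\varphi_1(x)+\varphi_3(z)$ is then constant along the level curves of $y$, so locally it equals $-\varphi_2(y)$, with $\varphi_2'\neq0$. In a small neighborhood the $\varphi_i$ are injective, and $F=0$ and $\varphi_1+\varphi_2+\varphi_3=0$ describe the same graph.
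\end{proof}

If $\kappa\equiv0$, then $(ii)$ holds outside $Z(F)\cap Z(F_xF_yF_z)$. Assume from now on that $\kappa\not\equiv0$, and let $S^*$ be the part of $Z(F)$ where $F_xF_yF_z\ne0$ and $\kappa\ne0$. The product of $\kappa$ with a power of $F_xF_yF_z$ extends holomorphically to $\Omega$. Since $Z(F)$ is irreducible, $Z(F)\setminus S^*$ is an analytic set of dimension at most one.

Cover $K$ by finitely many small polydiscs, and rescale each of them. We may then assume that $F$ is holomorphic near $\cD_5^3$ and that $A,B,C\subset\cD_1$. We restrict $Z(F)$ and $S^*$ to $\D_5^3$. Each nonsingular point of $Z(F)\setminus S^*$ is isolated in at least one of the three slices of this set obtained by fixing a coordinate. By (T1), there are $O(1)$ singular points, and $O(1)$ isolated points in each slice. Hence $Z(F)\setminus S^*$ contains $O(|A|+|B|+|C|)$ grid points, and it remains to bound
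\[
M:=|S^*\cap(A\times B\times C)|.
\]

\subsection{Sheets and edges}

An \emph{analytic family} is given by functions $\Phi_1,\dots,\Phi_l,\phi$ that are holomorphic near $\cD_1^k\times\cD_5^m$. For $\alpha\in\cD_1^k$ put
\[
V_\alpha:=\{q\in\D_5^m\mid \Phi_1(\alpha,q)=\dots=\Phi_l(\alpha,q)=0\},\qquad \phi_\alpha:=\phi(\alpha,\cdot).
\]
When $\phi$ is not mentioned we take $\phi=1$. Let $u$ be the first coordinate on $\C^m$, and let $V_\alpha^\circ$ be the set of points near which $V_\alpha$ is the graph of a holomorphic map of $u$. A \emph{sheet} over a connected set $T\subset\C$ is a continuous map $f:T\to V_\alpha^\circ$ with $u\circ f=\mathrm{id}$. Since $u$ is a local biholomorphism on $V_\alpha^\circ$, a sheet is determined by any one of its values.

\begin{definition}
Let $0<\eta<1/10$. An \emph{$\eta$-cell} is a pair $(T,U)$, called its \emph{core} and its \emph{envelope}, of one of the two forms
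\begin{align*}
&T=\overline{D(o,\eta r)}, && U=D(o,r);\\
&T=\{o+te^{i\theta}\mid r_1\le t\le r_2,\ |\theta-\theta_0|\le\eta\}, && U=\{u\mid \eta r_1<|u-o|<r_2/\eta\},
\end{align*}
where $r>0$ and $0<r_1<r_2$. A collection of cells has \emph{bounded overlap} if each point of $\C$ lies in $O(1)$ of the envelopes.
\end{definition}

\begin{proposition}\label{prop:sheets}
For every analytic family there are $\eta_0>0$ and measures $\mu_\alpha$ on $\C$, of mass $O(1)$, with the following property. Let $(T,U)$ be an $\eta$-cell with $\eta\le\eta_0$ and $\mu_\alpha(U)<1$. Then every $q\in V_\alpha^\circ$ with $u(q)\in T$ and $\|q\|\le2$ lies on a sheet $f$ over $T$ with $\|f-q\|\le1$. Moreover, either $\phi_\alpha\circ f\equiv0$, or the values of $\phi_\alpha\circ f$ are nonzero and any two of them make an angle of at most $\pi/7$.
\end{proposition}

We call a cell \emph{bad for $\alpha$} if $\mu_\alpha(U)\ge1$. In a collection with bounded overlap, only $O(1)$ cells are bad for any given $\alpha$.

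\begin{definition}
The \emph{fan} of an ordered pair of distinct numbers $u_0,u_1$ is
\[
\{u_0+te^{i\theta}(u_1-u_0)\mid 0\le t\le1,\ |\theta|\le\eta/2\}.
\]
An \emph{edge} on $V_\alpha$ consists of an $\eta$-cell $(T,U)$, a sheet $f$ over $T$ with $\|f\|\le2$, and a pair $u_0,u_1$ whose fan lies in $T$. The edge \emph{starts} at $f(u_0)$ and \emph{ends} at $f(u_1)$.
\end{definition}

\begin{proposition}\label{prop:edges}
Fix an analytic family, $\eta\le\eta_0$, and an integer $s$. Let $G\subset V_\alpha^\circ\cap\cD_1^m$ be finite. Suppose that some pairs of points of $G$ are forbidden, with each point in at most $s$ forbidden pairs. Then there are $\Omega(|G|)-O(1)$ edges on $V_\alpha$, each joining a pair of points of $G$ that is not forbidden, whose cells have bounded overlap. The constants do not depend on $\alpha$ or $G$.
\end{proposition}

Each argument below involves finitely many families, and we fix an $\eta$ that is small enough for all of them.

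We say that $w''\in\C$ lies \emph{between} $w$ and $w'$ if it equals one of them, or if $w-w''$ and $w'-w''$ make an angle of at least $\pi/3$.

\begin{lemma}\label{lem:between}
For every $w\in\C$ and every finite $W\subset\C$, there is a set $W'\subset W$ of at most six points such that each point of $W$ lies between $w$ and some point of $W'$.
\end{lemma}
\begin{proof}
Cover the plane by six closed cones of angle $\pi/3$ with apex $w$. In each cone that meets $W$, choose a point $w'\in W$ farthest from $w$. Let $w''\ne w,w'$ be a point of $W$ in that cone. In the (possibly degenerate) triangle $ww'w''$, the angles at $w'$ and $w''$ add up to at least $2\pi/3$, and the angle at $w''$ is at least as large as the angle at $w'$.
\end{proof}

\subsection{Quadruples}
Define
\[
Y:=\{(p,p')\in S^*\times S^*\mid p=(x,y,z),\ p'=(x',y',z),\ h(p)\ne h(p')\}.
\]
This is a three-dimensional manifold, on which both $(x,x',z)$ and $(y,y',z)$ are local coordinates. The next lemma is the complex counterpart of the selection of close quadruples $(a,a',b,b')$ in \cite{SZ}.

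\begin{lemma}\label{lem:Q}
Either $M=O(|C|)$, or there is a set $Q\subset Y$ of $\Omega(M)$ pairs of grid points on which $(x,x')$ takes $O(|A|^2|C|/M)$ values and $(y,y')$ takes $O(|B|^2|C|/M)$ values.
\end{lemma}
\begin{proof}
Consider the family $V_c=\{(x,y)\mid F(x,y,c)=0\}$, with $u=x$. The slice of $S^*$ at height $c$ lies in $V_c^\circ$. Since $\kappa\ne0$, the level sets of $h$ on this slice are discrete, so they have size $O(1)$ by (T1). For each $c\in C$, apply Proposition~\ref{prop:edges} to the grid points of the slice, forbidding pairs with equal values of $h$. Unless $M=O(|C|)$, this gives $\Omega(M)$ edges in total.

Now add a parameter $w\in\cD_1$, and consider the two families with the same sets $V_c$ and with $\phi=x-w$ and $\phi=y-w$ respectively. For an edge $e$ on $V_c$, let $A_e$ be the set of $w\in A$ such that the cell of $e$ is bad for $(c,w)$ in the first family. Define $B_e\subset B$ in the same way from the second family. Bounded overlap gives
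\[
\sum_e|A_e|=O(|A||C|),\qquad \sum_e|B_e|=O(|B||C|).
\]
We can therefore keep at least half of the edges, so that each kept edge has $|A_e|=O(|A||C|/M)$ and $|B_e|=O(|B||C|/M)$. Let $Q$ be the set of pairs (start, end) of the kept edges. By bounded overlap each pair comes from $O(1)$ edges, so $|Q|=\Omega(M)$.

Let $e$ go from $(a,b)$ to $(a',b')$. The function $y-w$ is not constant on the sheet of $e$, because $dy/dx\ne0$ at $(a,b)$. Hence, for $w\in B\setminus B_e$, Proposition~\ref{prop:sheets} shows that $b-w$ and $b'-w$ are nonzero and make an angle of at most $\pi/7$. So $B_e$ contains every point of $B$ between $b$ and $b'$. Fix $b$, and apply Lemma~\ref{lem:between} to $b$ and the set of all $b'$ such that $(b,b')$ occurs in $Q$. This set is covered by six of the sets $B_e$, so its size is $O(|B||C|/M)$. Summing over $b$ bounds the number of pairs $(b,b')$. The pairs $(a,a')$ are counted in the same way.
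\end{proof}

\subsection{Incidences}\label{sec:applyinc}
Consider an analytic family whose first two coordinates are $u,v$. By an \emph{incidence} we mean a pair $(\alpha,q)$ with $q\in V_\alpha^\circ\cap\cD_1^m$. Its \emph{curve} is $\alpha$, its \emph{point} is $(u(q),v(q))\in\C^2$, and its \emph{germ} is the germ at $u(q)$ of $v$, viewed as a function of $u$ on $V_\alpha$ near $q$.

\begin{theorem}\label{thm:inc}
Fix an analytic family and an integer $s$. Let $E$ be a finite set of incidences, with set of points $\Pi$ and set of curves $\Gamma$. Call two points of $\Pi$ \emph{tied} if more than $s$ curves have incidences in $E$ with both of them. Suppose that\\
$(a)$ at most $s$ elements of $E$ have any given germ, and\\
$(b)$ each point is tied to at most $s$ others.\\
Then $|E|=O\big(|\Pi|^{2/3}|\Gamma|^{2/3}+|\Pi|+|\Gamma|\big)$.
\end{theorem}

We apply this to the family
\[
V_{a,a'}=\{(y,y',z)\mid F(a,y,z)=F(a',y',z)=0\},\qquad u=y,\quad v=y'.
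\]
By the implicit function theorem, each element of $Q$ is an incidence, with curve $(a,a')$ and point $(b,b')$. To check $(a)$ and $(b)$ we use two functions on $Y$,
\[
\sigma:=\frac{y_z(p')}{y_z(p)},\qquad \sigma^*:=\frac{g(p')}{g(p)}.
\]
They are the slope $dy'/dy$ at fixed $(x,x')$ and the slope $dx'/dx$ at fixed $(y,y')$. Differentiation with respect to $z$ at fixed $y$ is given by $\bd_z+g\bd_x$, and $(\bd_z+g\bd_x)\log y_z=y_{zz}/y_z-y_{xz}/y_x=h$. Therefore
\begin{equation}\label{eq:twist}
\frac{\bd\log\sigma}{\bd z}\Big|_{y,y'}=\frac{\bd\log\sigma^*}{\bd z}\Big|_{x,x'}=h(p')-h(p)\ne0 .
\end{equation}
So the maps $(y,y',\sigma)$ and $(x,x',\sigma^*)$ have discrete fibers on $Y$, and these have size $O(1)$ by (T1). For the first map, this gives $(a)$.

For $(b)$, let $Y_P$ be the fiber of $(y,y')$ over $P\in\C^2$, and let $Y(P,P_1)$ be the set of pairs $(q,q_1)\in Y_P\times Y_{P_1}$ with the same $(x,x')$. If this set is discrete, then it has size $O(1)$ by (T1). So if $s$ is large enough and $P,P_1$ are tied, the analytic set $Y(P,P_1)$ contains a complex curve. On that curve $\sigma^*(q)=\sigma^*(q_1)$, since a pair with different slopes is a transversal intersection in the $(x,x')$-plane, and is therefore isolated.

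Fix $P$, and let $Z_P$ be the set of pairs $(q,q_1)\in Y_P\times Y$ with the same $(x,x',\sigma^*)$. Its projection to $Y_P$ has finite fibers, so $Z_P$ has real dimension at most two. Map $Z_P$ to $\C^2$ by the coordinates $(y,y')$ of $q_1$. We have just seen that the fiber over any point tied to $P$ has real dimension two. By (T2) there are $O(1)$ such points, which proves $(b)$.

Lemma~\ref{lem:Q} and Theorem~\ref{thm:inc} now show that either $M=O(|C|)$ or
\[
M=O\left(\Big(\frac{|A||B||C|}{M}\Big)^{4/3}+\frac{(|A|^2+|B|^2)|C|}{M}\right).
\]
Solving for $M$ gives $(i^*)$.

Finally, let $F$ be a polynomial of degree $d$ with $\kappa\not\equiv0$. Split each of $A,B,C$ into its parts inside and outside $\cD_1$, and invert the outer parts. Clearing denominators gives eight counting problems in $\cD_1^3$, for irreducible polynomials of degree at most $3d$ that involve all three variables. By Lemma~\ref{lem:flat}, none of these has identically zero curvature. Scale their coefficients to lie in $\cD_1$, and include the coefficients among the parameters of every family above. All constants then depend only on $d$. This proves Theorem~\ref{thm:main2}.\qed

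\section{Proofs of Propositions \ref{prop:sheets} and \ref{prop:edges}}\label{sec:key}

\subsection{Overview of the proofs}
The continuation of a sheet can fail because it meets a singular or branch point, or because it leaves the polydisc. There are boundedly many such points, and we show that leaving the polydisc uses up a definite amount of area. The measure $\mu_\alpha$ records both obstructions, together with the isolated zeros of $\phi_\alpha$. Over a cell that avoids them, $\phi_\alpha$ is close to a constant multiple of a power of $u-o$, so its argument hardly changes on the core. To produce edges, we then show that every finite set contains many small groups of points, each of which is either a tight cluster or a rapidly expanding sequence near a ray.

\subsection{Two consequences of tameness}
Fix an analytic family. We drop $\alpha$ from the notation; no constant will depend on it. By (T1), the fibers of $u$ on $V^\circ$ have size at most some constant $\nu$. The image of a sheet over a compact segment or circular arc $I$ is a connected component of $V^\circ\cap u^{-1}(I)$. Hence, again by (T1), all such sheets form a definable family.

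\begin{lemma}\label{lem:arg}
If $\phi$ has no zero on a sheet over a segment or a circular arc, then a continuous branch of $\arg\phi$ has oscillation $O(1)$ on that sheet.
\end{lemma}
\begin{proof}
The part of the sheet on which $\phi$ is real has $O(1)$ components, and $\arg\phi$ is constant on each of them. So $\arg\phi$ takes $O(1)$ values in $\pi\mathbb Z$.
\end{proof}

\begin{lemma}\label{lem:slow}
There is $\delta_0>0$ with the following property. If $f$ is a sheet over a segment $\{o+te^{i\theta}\mid t_1\le t\le t_2\}$ with $t_1>0$, and $t\|f'\|\le\delta_0$ along the segment, then the values of $f$ at the two endpoints differ by at most $1/4$.
\end{lemma}
\begin{proof}
Suppose that for each $\delta>0$ some sheet with $t\|f'\|\le\delta$ violates the conclusion, and let $\Theta(\delta)$ be the infimum of $t_2/t_1$ over these sheets. The function $\Theta$ is definable. Integration gives $1/4\le\delta\log(t_2/t_1)$, so $\Theta(\delta)\ge e^{1/(4\delta)}$. This contradicts (T3).
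\end{proof}

\subsection{Continuation of sheets}
Fix $\delta>0$ with $2\delta\le\delta_0$ and $4\pi\nu\delta\le1/4$. The closure of $V^\circ$ in $\D_5^m$ is the union of the one-dimensional components of $V$ on which $u$ is not constant. It differs from $V^\circ$ by a discrete set $X_1$. Let $X_2$ be the set of isolated zeros of $\phi$ on $V^\circ$. Define
\[
\mu(U):=\big|(X_1\cup X_2)\cap u^{-1}(U)\big|+\delta^{-2}\,\mathrm{area}\big(V^\circ\cap u^{-1}(U)\big).
\]
The sets $X_1,X_2$ have size $O(1)$ by (T1). The area of a complex curve is the sum of the areas of its images under the coordinate functions, counted with multiplicity. Each value has $O(1)$ isolated preimages under each coordinate, so $V^\circ$ has area $O(1)$. Thus $\mu$ has mass $O(1)$.

\begin{lemma}\label{lem:disc}
Let $q\in V^\circ$ with $\|q\|\le4$, and suppose that $D=D(u(q),r)$ has $\mu(D)<1$. Then $q$ lies on a sheet $f$ over $D$, with $\|f-q\|\le1/4$ and $\|f'(u(q))\|\le\delta/r$.
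\end{lemma}
\begin{proof}
Let $D'\subset D$ be the largest concentric disc over which there is a sheet $f$ through $q$. The area of this sheet is less than $\delta^2$, so the mean value inequality gives
\[
\|f'(w)\|\le\delta/\dist(w,\bd D')\qquad(w\in D').
\]
Apply Lemma~\ref{lem:slow} along each radius, with $o$ the endpoint of that radius on $\bd D'$. We get $\|f-q\|\le1/4$ on $D'$.

Suppose that $D'\ne D$. At each $w\in\bd D'$ the sheet has a limit point in $\D_5^m$. This limit point is not in $X_1$, because $\mu(D)<1$, so it is in $V^\circ$. The local sheet through it shares a value with $f$, and so continues $f$ to a neighborhood of $w$. Thus $f$ extends to a larger disc, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sheets}]
First let $U=D(o,r)$. Lemma~\ref{lem:disc} gives a sheet $f$ through $q$ over $D(u(q),r/2)$. No point of $X_2$ lies over $U$, so $\phi\circ f$ either vanishes identically or has no zeros. In the second case $\arg(\phi\circ f)$ is harmonic, and has oscillation $O(1)$ by Lemma~\ref{lem:arg}. As $T$ lies within distance $2\eta r$ of $u(q)$, the oscillation on $T$ is $O(\eta)$.

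Now let $U$ be an annulus, and put $U':=\{u\mid 2\eta r_1<|u-o|<r_2/(2\eta)\}$. At any point of $V^\circ$ over $U'$ of norm at most $4$, Lemma~\ref{lem:disc} applies with radius $|u-o|/2$. So a path in $U'$ can be lifted to $V^\circ$ as long as the norm stays at most $4$, and along the lift $|u-o|\,\|f'\|\le2\delta$.

Starting from $q$, lift the circle with center $o$ repeatedly. Each turn moves the point by at most $4\pi\delta$. The lift closes up after some number $j\le\nu$ of turns, and it stays within $1/4$ of $q$. From each of its points, lift the radial segment across $U'$ in both directions. By Lemma~\ref{lem:slow}, this moves the point by at most a further $1/4$, so all these lifts exist. By uniqueness of lifting they agree with the local sheets of Lemma~\ref{lem:disc}. Together they define a locally biholomorphic map
\[
\tilde f:W\to V^\circ,\qquad W:=\{w\mid o+w^j\in U'\},\qquad u(\tilde f(w))=o+w^j,\qquad \|\tilde f-q\|\le1/2 .
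\]
A branch of $w=(u-o)^{1/j}$ on $T$ gives the required sheet through $q$.

If $\phi\circ\tilde f$ is not identically zero, then it has no zeros, so it equals $w^{N}e^{\psi(w)}$ for an integer $N$ and a function $\psi$ holomorphic on $W$. Lemma~\ref{lem:arg}, applied to $2j$ semicircles and to radial segments, shows that $N=O(1)$ and that $\im\psi$ has oscillation $O(1)$ on $W$. Write $W=\{\rho_1<|w|<\rho_2\}$. The gradient estimate for harmonic functions gives $|w\psi'(w)|=O(1)$ on the circles $|w|=2\rho_1$ and $|w|=\rho_2/2$. So the Laurent coefficients of $\psi$ satisfy
\[
|c_i|=O\big((2/\rho_2)^i\big),\qquad |c_{-i}|=O\big((2\rho_1)^i\big)\qquad(i\ge1).
\]
Over $T$ we have $\rho_1/\tau\le|w|\le\tau\rho_2$, where $\tau=(2\eta)^{1/j}$. For small $\eta$ it follows that $|\psi-c_0|=O(\tau)$ there. The argument of $\phi$ therefore varies by $O(\eta+\eta^{1/\nu})$ on the sheet. In both cases the variation is at most $\pi/7$ once $\eta_0$ is small enough.
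\end{proof}

\subsection{Grouping the points}

\begin{lemma}\label{lem:groups}
Fix $0<\eta<1/10$ and an integer $\ell\ge2$. Every finite $A\subset\C$ contains $\Omega(|A|)-O(1)$ groups of $\ell$ points, each with an associated $\eta$-cell, such that the cells have bounded overlap, and any two points of a group can be ordered so that their fan lies in the core of its cell.
\end{lemma}
\begin{proof}
Put $\lambda=100/\eta$, and let $L\ge4$ be a large integer to be chosen at the end. Until then, the implied constants depend on $\eta$ and $\ell$ but not on $L$. We may assume that $|A|\ge L$.

\smallskip
\noindent\emph{A set of reference points.}
For $a\in A$, take the smallest closed disc with center $a$ that contains at least $L$ points of $A$, and let $r(a)$ be its radius. Go through these discs in order of increasing radius, keeping each one that is disjoint from those already kept. Let $R$ be the set of centers of the kept discs, so that $|R|\le|A|/L$, and put $\rho(u):=\dist(u,R)$. Each disc meets a kept disc that is no larger, so $\rho(a)\le2r(a)$. Hence $D(a,\rho(a)/2)$ contains fewer than $L$ points of $A$.

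Call $\overline{D(a,\rho(a)/\lambda)}$ the \emph{small disc} of $a$. Go through $A\setminus R$ in order of decreasing $\rho$, keeping each point that is not in the small disc of a point already kept. Let $A'$ be the set of kept points. Their small discs cover $A\setminus R$, and distinct $a,a'\in A'$ satisfy $|a-a'|>\max\{\rho(a),\rho(a')\}/\lambda$. Comparing areas, we see that for any $u\in\C$ and $t>0$,
\begin{equation}\label{eq:pack}
\text{only $O(1)$ points $a\in A'$ have $\rho(a)=\Omega(t)$ and $|a-u|=O(t)$.}
\end{equation}

\smallskip
\noindent\emph{Clusters.}
Suppose that at least $|A|/(4L)$ points $a\in A'$ have $\ell$ or more points of $A$ in their small discs. For each such $a$, take $\ell$ of these points as a group, with the cell whose envelope is $D(a,\rho(a)/2)$. The fans lie within $3\rho(a)/\lambda$ of $a$, so they lie in the core. If $u$ is in this envelope, then $\frac23\rho(u)\le\rho(a)\le2\rho(u)$. So \eqref{eq:pack} gives bounded overlap, and we are done.

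Otherwise, these discs and $R$ together contain at most half of $A$. The other small discs contain fewer than $\ell$ points each, so $|A'|\ge|A|/(2\ell)$. We assume this from now on.

\smallskip
\noindent\emph{Crowded points.}
For $a\in A'$, let $o(a)$ be a nearest point of $R$. Call $a$ \emph{crowded} if some $o'\in R$ satisfies $\rho(a)/\lambda\le|o'-o(a)|\le\lambda\rho(a)$. We claim that there are $O(|R|)$ crowded points.

List $R$ as $o_1,o_2,\dots$, each time choosing a point whose distance $d_j$ from the earlier points is largest, with $d_1=\infty$. Then $d_j$ is nonincreasing, and for each $t>0$ every point of $R$ is within $t$ of some $o_j$ with $d_j>t$. Let $a$ be crowded, and take $t=\rho(a)/(3\lambda)$. The points $o(a)$ and $o'$ are within $t$ of two different such points, say $o_i$ and $o_j$ in some order, with $i<j$. Then
\[
t<d_j\le|o_i-o_j|=O(\rho(a)),\qquad |a-o_j|=O(\rho(a))=O(d_j).
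\]
By \eqref{eq:pack}, each $j$ arises from $O(1)$ points $a$. This proves the claim.

\smallskip
\noindent\emph{Expanding sequences.}
For $a\in A'$ that is not crowded, put $J(a):=R\cap D(o(a),\rho(a)/\lambda)$. This set has diameter at most $2\rho(a)/\lambda$, and its distance from the rest of $R$ is at least $(\lambda-1)\rho(a)$. Two subsets of $R$, each of which has diameter smaller than its distance from its complement, are nested or disjoint. So at most $2|R|$ different sets $J$ occur. Choose a point $o_J$ in each. If $J(a)=J$, then $\rho(a)\le|a-o_J|\le2\rho(a)$.

Classify the uncrowded points $a$ by $J=J(a)$ and by the direction of $a-o_J$, using arcs of length at most $\eta/10$. There are $O(|R|)$ classes. By \eqref{eq:pack}, a class has $O(1)$ points in each dyadic range of $|a-o_J|$. We can therefore keep a constant fraction of each class, so that successive distances from $o_J$ have ratio at least $\lambda^2$. Cut each resulting sequence into groups of $\ell$ successive points, discarding fewer than $\ell$ points. This gives $\Omega(|A|)-O(|A|/L)$ groups, which is $\Omega(|A|)$ when $L$ is large enough.

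To each group assign the cell of the second form in which $o=o_J$, the direction $\theta_0$ is the middle of the arc, $r_1$ is the smallest distance from $o_J$ in the group, and $r_2$ is twice the largest. Let $u_0,u_1$ be in the group, with $u_0$ closer to $o_J$. The directions of $u_0-o_J$ and $u_1-u_0$ are both within $\eta/5$ of $\theta_0$. So each point $u$ of their fan has the direction of $u-o_J$ within $\eta$ of $\theta_0$, and $|u_0-o_J|\le|u-o_J|\le2|u_1-o_J|$. Thus the fan lies in the core.

Envelopes from one class are disjoint, since $\lambda^2>2/\eta^2$. If $u$ lies in an envelope associated with $J$, then $J$ is within $2r_1/\lambda\le|u-o_J|/50$ of $o_J$, while $R\setminus J$ is at distance at least $(\lambda-1)r_2/4\ge20|u-o_J|$ from $o_J$. Hence $J=R\cap D(u,2\rho(u))$ is determined by $u$. Each $J$ has $O(1)$ classes, so the overlap is bounded.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:edges}]
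Apply Lemma~\ref{lem:groups} with $\ell=\nu(s+2)$ to $u(G)$, which has at least $|G|/\nu$ elements. Discard the $O(1)$ groups whose cells are bad for $\alpha$. In each remaining group, choose a point of $G$ over each element. By Proposition~\ref{prop:sheets}, each chosen point lies on a sheet over the core, of norm at most $2$. There are at most $\nu$ sheets over the core, so one of them contains $s+2$ chosen points. Two of these form a pair that is not forbidden, and in a suitable order they give an edge.
\end{proof}

\section{An incidence bound}\label{sec:inc}

We now prove Theorem~\ref{thm:inc}. Since any finite configuration can be scaled into the unit polydisc, its special case for lines is the complex Szemer\'edi--Trotter theorem of T\'oth \cite{Toth} and Zahl \cite{Zahl}; in particular the bound is sharp. The proof counts pairs of edges that leave one point in nearly the same direction. A curve that passes between the two edges must, in effect, cross one of them. As in Sz\'ekely's proof of the real theorem \cite{Sze}, there are only $O(|\Gamma|^2)$ crossings.

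\begin{proof}[Proof of Theorem~\ref{thm:inc}]
For each $\alpha\in\Gamma$, apply Proposition~\ref{prop:edges} to $\{q\mid(\alpha,q)\in E\}$, forbidding pairs whose points are tied. By $(b)$, and since $u$ has bounded fibers, each $q$ is in $O(1)$ forbidden pairs. Unless $|E|=O(|\Gamma|)$, we obtain $\Omega(|E|)$ edges. We write $f_e$ for the sheet of an edge $e$.

The fiber products of $V_\alpha$ and $V_\beta$ over $u$ form an analytic family with parameter $(\alpha,\beta)$. Equip it with the function $\phi(q,\tilde q)=v(q)-v(\tilde q)$. A sheet of this family is the same as a sheet of $V_\alpha$ together with a sheet of $V_\beta$ over the same set. Say that $\beta\in\Gamma$ \emph{crosses} an edge on $V_\alpha$ if the cell of that edge is bad for $(\alpha,\beta)$. By bounded overlap, $\beta$ crosses $O(1)$ edges on each $V_\alpha$. We can therefore keep $\Omega(|E|)$ edges, each crossed by at most
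\[
k=O(|\Gamma|^2/|E|)
\]
curves.

A \emph{wedge} is a pair $(e,e')$ of kept edges, with $u$-coordinates $u_0,u_1$ and $u_0,u_1'$, such that
\begin{itemize}
\item $e$ and $e'$ start at the same point of $\Pi$, with different germs;
\item $|u_1-u_0|\le|u_1'-u_0|$, and $u_1-u_0$ and $u_1'-u_0$ make an angle of at most $\eta/2$.
\end{itemize}
The segment $[u_0,u_1]$ then lies in both fans, and hence in both cores. The \emph{tip} of the wedge is the point of $\Pi$ at which $e$ ends, its \emph{outer curve} is the curve of $e'$, and its \emph{height} is the number $v(f_{e'}(u_1))$.

Sort the edges into $O(|\Pi|)$ classes by starting point and approximate direction. By the Cauchy--Schwarz inequality, $\Omega(|E|^2/|\Pi|)$ pairs of edges lie in a common class. By $(a)$ and bounded overlap, $O(|E|)$ of these pairs have equal germs. So, unless $|E|=O(|\Pi|)$,
\begin{equation}\label{eq:wedges}
\text{there are $\Omega(|E|^2/|\Pi|)$ wedges.}
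\end{equation}

Fix a tip $P=(u_1,w)$. Consider a wedge $(e,e')$ with tip $P$ and height $w'$, and any wedge with tip $P$, outer curve $\beta$, and height $w''$. We claim that if $w''$ lies between $w$ and $w'$, then $\beta$ crosses $e$ or $e'$.

Suppose that it crosses neither. The second wedge provides a point $q''\in V_\beta^\circ$ with $u(q'')=u_1$, $v(q'')=w''$, and $\|q''\|\le2$. Apply Proposition~\ref{prop:sheets} to the points $(f_e(u_1),q'')$ and $(f_{e'}(u_1),q'')$ of the two fiber products, with the cells of $e$ and $e'$ respectively. Each application continues $q''$ along $[u_0,u_1]$, and by uniqueness both give the same sheet $f''$ of $V_\beta$. Each of the functions
\[
v\circ f_e-v\circ f''\qquad\text{and}\qquad v\circ f_{e'}-v\circ f''
\]
on $[u_0,u_1]$ either vanishes identically, or has no zeros and turns by at most $\pi/7$. They agree at $u_0$. If their common value were zero, both would vanish on the segment, and $e,e'$ would have the same germ. So their values at $u_1$, which are $w-w''$ and $w'-w''$, are nonzero and make an angle of at most $2\pi/7<\pi/3$. Thus $w''$ does not lie between $w$ and $w'$, and the claim follows.

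Apply Lemma~\ref{lem:between} to $w$ and the set of heights of wedges with tip $P$. By the claim, there are at most twelve edges such that every outer curve crosses one of them. So at most $12k$ outer curves occur with tip $P$.

Given the tip and the outer curve, there are $O(1)$ choices for $e'$, because its envelope contains $u_1$. The edge $e'$ determines the starting point, which is not tied to $P$. This leaves at most $s$ choices for the curve of $e$, and then $O(1)$ choices for $e$. Hence there are $O(k|\Pi|)$ wedges. Comparing with \eqref{eq:wedges} gives $|E|^3=O(|\Pi|^2|\Gamma|^2)$.
\end{proof}

\section{The real case}\label{sec:real}

Over $\R$ the order does the work of Section~\ref{sec:key}, and the argument becomes close to that of \cite{SZ}. For o-minimal incidence bounds in the real plane, see also Basu and Raz \cite{BR}.

\begin{proof}[Proof of Theorem~\ref{thm:main3}]
By (T4), $S$ is a $C^3$ surface near each of its points outside a definable set of dimension at most one. If some coordinate of the normal vector vanishes on an open piece of this surface, then that piece is locally an axis-parallel cylinder, and $(ii)_\R$ holds with some $\varphi_i=0$. Where no coordinate of the normal vanishes, $\kappa$ is defined. If it vanishes on an open piece, the proof of Lemma~\ref{lem:flat} gives $(ii)_\R$.

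Otherwise, define $S^*$ as before. Then $S\setminus S^*$ has dimension at most one. It is a union of $O(1)$ points and arcs, on each of which some coordinate is injective, so it contains $O(|A|+|B|+|C|)$ grid points.

As our families $V_\alpha=V_\alpha^\circ$ we now use the slices of $S^*$, the fibers of $(x,x')$ on $Y$, and the fiber products of the latter over $u$, with the same functions $\phi$ as before. These are definable families. Each member has $O(1)$ components, and each component is the graph of a continuous map on an open interval of $u$. We take a cell to be a nondegenerate compact interval $T=U$, we take the fan of $u_0,u_1$ to be the interval between them, and we drop all conditions on norms.

Let $\mu_\alpha$ have a unit mass at each finite endpoint of the open intervals above, and at the $u$-coordinate of each boundary point of $\{\phi_\alpha=0\}$ in $V_\alpha$. Its mass is $O(1)$ by (T1). If $\mu_\alpha(T)<1$, then each point over $T$ lies on a sheet over $T$, on which $\phi_\alpha$ is identically zero or has constant sign. This replaces Proposition~\ref{prop:sheets}. To replace Proposition~\ref{prop:edges}, cut the points of $G$ on each component into blocks of $s+2$ consecutive points, choose in each block a pair that is not forbidden, and let $T$ be the interval that it spans.

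The proofs of Lemma~\ref{lem:Q} and Theorem~\ref{thm:inc} now apply as written, with ``germ'' read as ``point and slope''. This reading suffices, because two sheets that agree on a nondegenerate interval have the same slope at its endpoint. Section~\ref{sec:applyinc} verifies $(a)$ in exactly this form. In the verification of $(b)$, a nondiscrete set $Y(P,P_1)$ contains a real arc, $Z_P$ has dimension at most one, and (T2) applies as before. All sets involved are definable uniformly in $S$, so the constants are uniform in definable families.
\end{proof}

\section{Application: Collinear triples on analytic curves}\label{sec:triples}

We use the classical converse of Abel's theorem, in the following form (see \cite[Chapter 4]{PP}). Let three germs of smooth holomorphic curves meet a line transversally at distinct points. Suppose that they carry nonconstant holomorphic functions whose values at the three points of intersection with any nearby line add up to zero. Then the three germs lie on an algebraic curve of degree three, possibly reducible.

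\begin{proof}[Proof of Theorem~\ref{thm:triples}]
Using local parametrizations of the branches of $\gamma$, cover $K$ by the images of $\cD_1$ under finitely many nonconstant holomorphic maps $\D_2\to\gamma$. As $\gamma$ is irreducible, no open piece of any of these images lies in an algebraic curve of degree at most three. Choose one map and one parameter for each of the $n$ points. It is enough to treat a fixed triple $\gamma_1,\gamma_2,\gamma_3$ of maps.

The triples $(x,y,z)\in\D_2^3$ for which $\gamma_1(x),\gamma_2(y),\gamma_3(z)$ are collinear form the zero set of a determinant that is not identically zero. Finitely many of its irreducible components meet $\cD_1^3$. Let $S$ be one that contains a triple of distinct points. Since $\D_2^3$ is a polydisc, $S=Z(F)$ for a holomorphic $F$ that vanishes to order one along $S$. If $F_z$ vanished on $S$, then near a generic point $S$ would contain discs parallel to the $z$-axis, and a piece of $\gamma_3$ would lie on a line. The same applies to $F_x$ and $F_y$. So Theorem~\ref{thm:main1} applies, and it remains to exclude $(ii)$.

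The map that sends a triple of distinct points in $S$ to its line has discrete fibers. So this line cannot be a function of one parameter alone on an open part of $S$. In particular, at a generic point of $S$ the three curves are smooth and the line is tangent to none of them. Each nearby line then meets each of the three germs once, and these triples form a neighborhood in $S$. If $(ii)$ held, the converse of Abel's theorem would place the germs on a cubic, a contradiction.
\end{proof}

\appendix
\section{Tools from o-minimal geometry}

Outside Section~\ref{sec:real} and Theorem~\ref{thm:main3}, \emph{definable} refers to the structure $\R_{\rm an}$, with $\C$ identified with $\R^2$. Its definable sets are those described by first-order formulas in polynomials and in restrictions to compact boxes of functions that are real-analytic near those boxes. In particular, a function holomorphic near a compact polydisc is definable on it, as are its derivatives. A \emph{definable family} consists of the fibers of a definable set under a coordinate projection. The structure $\R_{\rm an}$ is o-minimal and satisfies (T3) \cite{vdD86}. The other three facts hold in every o-minimal expansion of the real field; see \cite{vdD98,vdDM}.

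\begin{itemize}
\item[(T1)] The members of a definable family have a bounded number of connected components, and these components again belong to a definable family. In particular, the number of isolated points of a member is bounded.
\item[(T2)] A definable map with finite fibers preserves dimension. A definable map on a set of dimension at most $k$ has finitely many fibers of dimension $k$, and their number is bounded in definable families.
\item[(T3)] Every function $f:(0,\infty)\to\R$ definable in $\R_{\rm an}$ satisfies $|f(t)|\le t^N$ for some $N$ and all large $t$.
\item[(T4)] For each $r$, a definable set is a finite union of definable $C^r$ cells, and the number of cells is bounded in definable families. The points added by taking the closure of a nonempty definable set form a set of smaller dimension.
\end{itemize}

\end{document}
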